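\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[The self-gravitating Hele-Shaw flow]{The self-gravitating Hele-Shaw flow:\\ convergence to the ball and eventual regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Darcy fluid driven by its own Newtonian attraction, a model also known as congested aggregation. We prove that, in every dimension, every solution with finite second moment converges to a ball. This answers a question of Craig, Kim and Yao, who treated planar patches. The proof rests on a sharp inequality between torsional rigidity and Newtonian energy.

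Our main result concerns regularity. In dimensions $N=2,3$, any compactly supported density with values in $[0,1]$ becomes, in finite time, the indicator function of an analytic strictly convex domain. This domain approaches the ball at the optimal rate $\exp(-4t/(N(N+2)))$. In higher dimensions the same holds whenever the support stays bounded, which we prove for rough data near the ball.

Our starting point is the method of Alazard and Koch for constant gravity: in free falling coordinates, the Baiocchi--Duvaut transform of the pressure solves an obstacle problem. For a self-generated field this reduction is only approximate. We show that the error is a power of the length scale, and we iterate over scales.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the large time behavior of a fluid region $\Omega(t)\subset\R^N$, $N\ge2$, which moves through a porous medium under its own gravity. The boundary is carried by the velocity $v$, which is given by Darcy's law:
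\[
v=-\nabla(p+\Phi),\quad \dv v=0\quad\text{in }\Omega(t),\qquad p=0\quad\text{on }\partial\Omega(t).
\]
Here $p$ is the pressure and $\Phi$ is the Newtonian potential of the fluid, $\Delta\Phi=\chi_{\Omega(t)}$. Pieces of fluid collide and cavities close, so one works with a density $\rho$ and the weak formulation
\begin{equation}\label{eq}
\partial_t\rho=\Delta p+\dv(\rho\nabla\Phi),\qquad \Delta\Phi=\rho,\qquad 0\le\rho\le1,\quad p\ge0,\quad p(1-\rho)=0 .
\end{equation}
This is the congested aggregation model of Craig, Kim and Yao \cite{CKY}. It is also the incompressible limit of the Keller--Segel equation \cite{HLP}.

We shall prove three things: $i)$ every solution converges to a ball, $ii)$ a solution whose support stays bounded has no singularities after a finite time, and $iii)$ it then converges exponentially fast, at an explicit optimal rate. For $N=2,3$, the support stays bounded for all compactly supported data. In this introduction we describe the two main arguments and the earlier work. Precise statements are given in Section~\ref{S:main}.

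\subsection{An approximate obstacle problem}
Suppose for a moment that gravity is constant. Alazard and Koch \cite{AK} pass to a frame in free fall, where gravity disappears and the fluid domain increases with time. The time integral of the pressure, introduced by Baiocchi \cite{Ba} and Duvaut \cite{Du}, then solves an obstacle problem. Caffarelli's theory shows that an arbitrary interface contained in a strip eventually becomes analytic.

For \eqref{eq}, no frame removes the field $\nabla\Phi$. This field depends on the solution, so there is no comparison principle, and for a rough domain it need not be Lipschitz. We therefore let a small ball of radius $r$ fall freely, for a time of order $r$. The residual field in this ball is $O(r^{1/2})$. After rescaling, the time integral $w$ of the pressure satisfies
\[
\Delta w=\rho+\dv F,\qquad |F|\le Cr^{1/2},\qquad \int(1-\rho)w\le Cr^{1/2}.
\]
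A stability estimate shows that $w$ is within $O(r^{1/4})$ of an exact solution of the obstacle problem. Two De Giorgi iterations remove the droplets and the cavities which this estimate does not see. As a result, the interface lies within distance $r^{1+\gamma}$, for some $\gamma>0$, of a surface with curvature $O(1/r)$. This gain is enough to repeat the argument at scale $r/2$.

\subsection{The second moment}
To start this iteration we need to know that the solution approaches a ball, and in particular that no mass escapes to infinity. For a patch $\rho=\chi_\Omega$,
\[
\frac{d}{dt}\int_\Omega|x|^2\,dx=2N\int_\Omega p\,dx-\frac1{|\mathbb S^{N-1}|}\iint_{\Omega\times\Omega}\frac{dx\,dy}{|x-y|^{N-2}},
\]
and $\int p$ is the torsional rigidity of $\Omega$. For $N=2$ the last term depends only on the area, and the right-hand side is nonpositive by Saint-Venant's inequality. This monotonicity is the basis of the convergence result in \cite{CKY}. For $N\ge3$ both terms are maximized by the ball, so symmetrization gives no sign. We obtain the sign by applying the planar inequality to every two-dimensional section of $\Omega$ and averaging.

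\subsection{Background}
\begin{enumerate}
\item Gradient flows with a density constraint were introduced by Maury, Roudneff-Chupin and Santambrogio \cite{MRS}. For the Newtonian energy, the flow was constructed by Craig \cite{Cr} and studied in \cite{CKY}. He, Li and Perthame \cite{HLP} obtained existence and uniqueness for \eqref{eq} when $N\ge3$.
\item The work closest to ours is \cite{CKY}. Theorem~1.2 there states that, for $N=2$, a bounded Lipschitz patch converges to a disk in $L^q$, $q<\infty$, and that the excess energy is $O(t^{-1/6})$. The remark which follows it leaves convergence for $N\ge3$ as an open question. Data which are not patches are listed there as another open direction. We know of no earlier regularity theorem for the free boundary of these weak solutions.
\item Without drift, flat or Lipschitz Hele-Shaw interfaces were studied by Choi, Jerison and Kim \cite{CJK} and by Chang-Lara and Guillen \cite{CLG}. Source terms are treated through the obstacle problem in \cite{CoJK,CKM}. For a given Lipschitz drift, Kim and Zhang \cite{KZ} proved that flat interfaces of viscosity solutions are Lipschitz, by a blow-up along approximate streamlines, and Zhang \cite{Zh} went on to $C^1$ regularity. These results do not apply to \eqref{eq}, where the drift is a priori only log-Lipschitz.
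\end{enumerate}

\subsection{Notations}
We write $B_r=B_r(0)$, $B=B_1$, $S=\partial B$ and $\kappa=\mathcal H^{N-1}(S)$. The fundamental solution of the Laplacian is $\cN$, with $\Delta\cN=\delta_0$. The torsion function of a bounded open set $U$ is the solution in $H^1_0(U)$ of $-\Delta u=1$. Suprema of measurable functions are essential suprema. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$.

\section{Main results}\label{S:main}

\subsection{The equations}
Let $\mathcal M$ be the set of measurable functions $\rho\colon\R^N\to[0,1]$ with $0<\int(1+|x|^2)\rho<\infty$. The gravity field of $\rho$ is
\[
b[\rho](x)=-\nabla\cN*\rho(x)=-\frac1\kappa\int\frac{x-y}{|x-y|^N}\rho(y)\,dy .
\]

\begin{definition}\label{D:sol}
A solution is a pair $(\rho,p)$ with the following properties. The map $\rho\colon[0,\infty)\to\mathcal M$ is weakly continuous in $L^2$, and $\int(1+|x|^2)\rho(t)$ is locally bounded. The function $p\in L^2_{\rm loc}([0,\infty);H^1(\R^N))$ is nonnegative, and $p(1-\rho)=0$ almost everywhere. Finally, with $b(t)=b[\rho(t)]$,
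\[
\partial_t\rho=\Delta p-\dv(\rho b)\quad\text{in the sense of distributions.}
\]
\end{definition}

For every $\rho_0\in\mathcal M$ there is exactly one solution with $\rho(0)=\rho_0$, and it coincides with the gradient flow studied in \cite{CKY}; see Appendix~\ref{S:app}.

The flux $\rho b-\nabla p$ is integrable and has zero integral, so the mass and the center of mass are conserved. The problem is invariant under translations and under $(\rho,p)\mapsto(\rho(t,\ell x),\ell^{-2}p(t,\ell x))$. We therefore assume from now on that
\begin{equation}\label{norm}
\int\rho_0=|B|,\qquad\int x\rho_0=0 .
\end{equation}
Standard potential estimates then give
\begin{equation}\label{b}
\dv b=-\rho,\qquad |b|\le C,\qquad |b(t,x)-b(t,y)|\le C|x-y|^{1/2}.
\end{equation}
Weak convergence of densities implies locally uniform convergence of their fields. In particular $b$ is continuous in $(t,x)$.

\subsection{Convergence in all dimensions}

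\begin{theorem}\label{T1}
Let $N\ge2$ and let $\rho_0\in\mathcal M$ satisfy \eqref{norm}. Then $t\mapsto\int|x|^2\rho(t)$ is nonincreasing, and
\[
\lim_{t\to\infty}\|\rho(t)-\chi_B\|_{L^q(\R^N)}=0\qquad\text{for all }1\le q<\infty .
\]
\end{theorem}

\subsection{Eventual regularity}
We call a solution \emph{confined} if the supports of all the $\rho(t)$, $t\ge0$, lie in one bounded set. For a function $h>-1$ on $S$ we put
\[
\Omega_h=\{s\omega:\ \omega\in S,\ 0\le s<1+h(\omega)\},
\]
and we identify $h$ with its extension which is homogeneous of degree zero.

\begin{theorem}\label{T2}
Let $N\ge2$, let $\rho_0\in\mathcal M$ satisfy \eqref{norm}, and set $\lambda=\frac4{N(N+2)}$.
\begin{enumerate}
\item (Confinement) If $N\in\{2,3\}$ and $\rho_0$ has compact support, then the solution is confined. In any dimension there is $c_*=c_*(N)>0$ such that the solution is confined if, for some $R\ge2$,
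\begin{equation}\label{small}
\supp\rho_0\subset B_R\quad\text{and}\quad\int|x|^2(\rho_0-\chi_B)\le c_*R^{2-N(N-2)/2}.
\end{equation}
\item (Eventual regularity) For every confined solution there is $T<\infty$ such that, for all $t\ge T$, $\rho(t)=\chi_{\Omega_{h(t)}}$ and $\Omega_{h(t)}$ is a strictly convex domain with analytic boundary.
\item (Decay) For such a solution there is a constant $A$ such that, for all $t\ge T$ and all multi-indices $\gamma$,
\[
\sup_S|\partial^\gamma h(t)|\le A^{|\gamma|+1}|\gamma|!\,e^{-\lambda t}.
\]
\item (Optimality) There are confined solutions with $\inf_{t\ge0}e^{\lambda t}\|\rho(t)-\chi_B\|_{L^1}>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ The datum may have infinitely many components or cavities, and it need not be an indicator function. By the time $T$, all the cavities have closed and all the mass has joined a single saturated body.

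$(ii)$ The excess of the energy $\frac12\int\rho\,\cN*\rho$ over its minimum is $O(\sup|h|^2)$. For $N=2$, the bound $O(t^{-1/6})$ of \cite{CKY} thus becomes $O(e^{-t})$.

$(iii)$ For $N\ge4$ we do not know whether every compactly supported datum gives a confined solution. We also do not estimate $T$ and $A$ in terms of $\rho_0$.
\end{remark}

\section{The pressure and the free falling coordinates}\label{S:p}

\subsection{The pressure}
The first point of the next lemma follows an argument from the theory of crowd motion \cite{MRS,DM}. For the second one, compare \cite{HLP}.

\begin{lemma}\label{L:p}
For almost every $t$, the functions $p=p(t)$ and $\rho=\rho(t)$ have the following properties.
\begin{enumerate}
\item If $\zeta\in H^1(\R^N)$ and $\zeta(1-\rho)=0$, then $\int\nabla p\cdot\nabla\zeta=\int\zeta$. In particular $\int|\nabla p|^2=\int p$, and $-\Delta p=1$ in any open set where $\rho=1$.
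\item The distribution $\Delta p+\chi_{\{p>0\}}$ is a nonnegative measure.
\item We have $p\le C\rho$. Moreover, for any ball $B_d(x)$, with $m=\int_{B_d(x)}\rho$,
\begin{equation}\label{sup}
\sup_{B_{d/4}(x)}p\le Cd^{-N}m\sup_{B_d(x)}p+Cm^{2/N}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t>0$ be a Lebesgue point of $s\mapsto p(s)\in H^1$ at which $p(1-\rho)=0$. We may assume that $\zeta\ge0$. The function $s\mapsto\int\rho(s)\zeta$ is differentiable at $t$ and is maximal there. Since $\nabla\zeta=0$ almost everywhere on $\{\rho<1\}$, we get
\[
\int\nabla p\cdot\nabla\zeta=\int\rho b\cdot\nabla\zeta=\int b\cdot\nabla\zeta=\int\rho\zeta=\int\zeta .
\]

(2) Take $\zeta=\varphi\min(p/\varepsilon,1)$ with $0\le\varphi\in C_c^\infty$, drop the nonnegative term containing $|\nabla p|^2$, and let $\varepsilon\to0$.

(3) Let $U$ be a ball and let $H\ge0$ be harmonic in $U$ with $H=p$ on $\partial U$. For $k\ge0$ we may use $\zeta_k=(p-H-k)_+\chi_U$ in (1). This gives $\int|\nabla\zeta_k|^2=\int\zeta_k=:f(k)$. By the Sobolev and H\"older inequalities,
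\[
f(k)\le C|\{\zeta_k>0\}|^{1+2/N}=C(-f'(k))^{1+2/N}.
\]
Hence $f$ vanishes for $k\ge Cf(0)^{2/(N+2)}$, and so $p\le H+C(\int_U\rho)^{2/N}$ in $U$. The same argument with $U=\R^N$ and $H=0$ gives $p\le C$, that is, $p\le C\rho$. For $U=B_s(x)$ with $d/2<s<d$, we have $H\le C\fint_{\partial U}p$ on $B_{d/4}(x)$. We average in $s$ and use $\int_{B_d(x)}p\le m\sup_{B_d(x)}p$.
\end{proof}

\subsection{Moving frames}
Given a time $t_0$, a scale $r\in(0,1]$ and a $C^1$ curve $\xi$, set
\[
t=t_0+rs,\quad x=\xi(t)+ry,\qquad \tilde\rho(s,y)=\rho(t,x),\quad \tilde p(s,y)=\frac{p(t,x)}r,\quad \tilde b(s,y)=b(t,x)-\xi'(t).
\]
We call $(\tilde\rho,\tilde p,\tilde b)$ a \emph{rescaled solution}, and we drop the tildes. The frame is \emph{free falling} if $\xi'=b(t,\xi)$. In that case $|\tilde b|\le Cr^{1/2}|y|^{1/2}$ by \eqref{b}.

A rescaled solution satisfies \eqref{sup} and $\dv b=-r\rho$. With
\[
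\sigma=1-\rho,\qquad \mu_s=\Delta p(s)+r\chi_{\{p(s)>0\}}\ge0,
\]
we therefore have
\begin{equation}\label{resc}
\partial_s\rho+\dv(\rho b)=\Delta p,\qquad \partial_s\sigma+\dv(\sigma b)=-\Delta p-r\rho\le-\mu_s .
\end{equation}
The last inequality replaces the monotonicity of the fluid domain used in \cite{AK}. Here is a first consequence. Let $D(s)=B_{R-\gamma s}(y_0)$ and suppose that $|b(s)|\le\gamma$ in $D(s)$. If $f$ is nonincreasing and $\zeta=f(|y-y_0|+\gamma s)$ is supported in $D(s)$, then
\begin{equation}\label{zeta}
\partial_s\zeta+b\cdot\nabla\zeta\le0 .
\end{equation}
Letting $\zeta$ increase to $\chi_{D(s)}$, we obtain, for $s_1\le s_2$,
\begin{equation}\label{shrink}
\int_{D(s_2)}\sigma(s_2)+\int_{s_1}^{s_2}\mu_s(D(s))\,ds\le\int_{D(s_1)}\sigma(s_1).
\end{equation}

\subsection{Droplets and cavities}
We shall use De Giorgi's iteration in the following form: if $m_k\ge0$, $\gamma>0$ and $D>1$, then
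\begin{equation}\label{DG}
m_{k+1}\le AD^km_k^{1+\gamma}\ \text{ for all }k,\quad m_0\le A^{-1/\gamma}D^{-1/\gamma^2}\qquad\Longrightarrow\qquad m_k\to0 .
\end{equation}
Set $K=N(N+2)/2$. In the next two lemmas we consider a rescaled solution, a radius $R>0$, a time $\theta>0$ and a number $\delta\in(0,1/4]$ such that
\begin{equation}\label{drift}
|b|\le R\delta/\theta\quad\text{in }[0,\theta]\times B_R .
\end{equation}
Constants may depend on $R$. We denote by $D_k(s)$ the ball centered at $0$ with radius $R(1-\delta s/\theta-\delta(1-2^{-k}))$. It contains $B_{(1-2\delta)R}$. The radii of $D_k(s)$ and $D_{k+1}(s)$ differ by $d_k=2^{-k-1}R\delta$.

\begin{lemma}[Droplets]\label{L:drop}
Assume \eqref{drift}. Suppose that $\theta\le\Lambda$, that $p\le\Lambda$ in $[0,\theta]\times B_R$, and that $\rho(0)=0$ in $B_R$. There is $c=c(N,R,\Lambda)>0$ such that, if
\[
\sup_{0\le s\le\theta}\int_{B_R}\rho(s)\le c\delta^K,
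\]
then $\rho(s)=0$ in $B_{(1-2\delta)R}$ for all $s\in[0,\theta]$.
\end{lemma}

\begin{proof}
Let $m_k=\sup_s\int_{D_k(s)}\rho(s)\le1$ and $Q_k=\sup_s\sup_{D_k(s)}p(s)$. Take $\zeta$ as in \eqref{zeta}, supported in $D_k(s)$, equal to $1$ on $D_{k+1}(s)$, and with $|\Delta\zeta|\le Cd_k^{-2}$. The first equation in \eqref{resc} gives $m_{k+1}\le C\Lambda d_k^{-2}Q_km_k$. By \eqref{sup}, $Q_{k+1}\le C(1+\Lambda)d_k^{-N}m_k^{2/N}$. Therefore
\[
m_{k+2}\le C(N,R,\Lambda)\,\delta^{-N-2}\,2^{(N+2)k}\,m_k^{1+2/N},
\]
and we apply \eqref{DG} to the sequence $(m_{2k})$.
\end{proof}

\begin{lemma}[Cavities]\label{L:hole}
Assume \eqref{drift}. Set $a(s)=\big(\fint_{B_{R/2}}p(s)-rR^2\big)_+$ and suppose that $A=\int_0^\theta a(s)\,ds>0$. There is $c=c(N,R)>0$ such that, if
\[
\int_{B_R}\sigma(0)\le c(\delta A)^N,
\]
then $\rho(\theta)=1$ in $B_{(1-2\delta)R}$.
\end{lemma}

\begin{proof}
Put $q=N/(N-1)$. We claim that, for almost every $s$,
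\begin{equation}\label{cap}
a(s)\,d_k\,|\{p(s)=0\}\cap D_{k+1}(s)|^{1/q}\le C\mu_s(D_k(s)).
\end{equation}
Let $H$ be harmonic in $D_k(s)$ with the boundary values of $p(s)$. Since $p+r|y|^2/(2N)$ is subharmonic, $H(0)\ge a(s)$. By Harnack's inequality, $H\ge cd_ka(s)$ in $D_{k+1}(s)$. On the other hand $-\Delta(H-p)\le\mu_s$. So $H-p$ is bounded above by the Green potential of $\mu_s$ in $D_k(s)$, whose $L^q$ norm is at most $C\mu_s(D_k(s))$. Chebyshev's inequality gives \eqref{cap}.

Choose $0=s_0<s_1<\dots\le\theta$ with $\int_{s_k}^{s_{k+1}}a=2^{-k-1}A$, and let $m_k=\int_{D_k(s_k)}\sigma(s_k)$. For $s\le s_{k+1}$, \eqref{shrink} gives
\[
|\{p(s)=0\}\cap D_{k+1}(s)|\ge\int_{D_{k+1}(s)}\sigma(s)\ge m_{k+1}.
\]
We integrate \eqref{cap} over $[s_k,s_{k+1}]$ and use \eqref{shrink} once more. This yields $4^{-k}\delta A\,m_{k+1}^{1/q}\le Cm_k$. Since $q/(q-1)=N$, \eqref{DG} shows that $m_k\to0$. Finally, $\int_{B_{(1-2\delta)R}}\sigma(\theta)\le m_k$ for all $k$, by \eqref{shrink}.
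\end{proof}

\section{Convergence to the ball}\label{S:conv}

\subsection{Torsional rigidity and Newtonian energy}
For $\rho\in\mathcal M$, set
\[
I(\rho)=\frac1\kappa\iint\frac{\rho(x)\rho(y)}{|x-y|^{N-2}}\,dx\,dy .
\]

\begin{proposition}\label{P:ineq}
Let $\rho\in\mathcal M$ and let $0\le u\in H^1(\R^N)$ satisfy $u(1-\rho)=0$. Then
\begin{equation}\label{ineq}
2N\int\big(2u-|\nabla u|^2\big)\le I(\rho).
\end{equation}
Equality holds if and only if $\rho$ is the indicator function of a ball and $u$ is the torsion function of this ball.
\end{proposition}

\begin{proof}
We recall Saint-Venant's inequality, proved by P\'olya \cite{Po}. If $0\le v\in H^1(\R^2)$ and $|\{v>0\}|\le m$, then
\begin{equation}\label{SV}
\int_{\R^2}\big(2v-|\nabla v|^2\big)\le\frac{m^2}{8\pi}.
\end{equation}
Equality holds exactly when $v=\frac14(m/\pi-|y-y_0|^2)_+$ for some $y_0$. Indeed, the symmetric rearrangement of an extremal function is the torsion function of the disk of area $m$, and the equality case in the P\'olya--Szeg\H{o} inequality \cite{BZ} applies.

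Let $dE$ be the invariant probability measure on the two-dimensional subspaces of $\R^N$, and let $\pi_E$ be the orthogonal projection onto $E$. For $\eta\in\R^N$ and $f\ge0$,
\begin{equation}\label{BP}
\int|\pi_E\eta|^2\,dE=\frac2N|\eta|^2,\qquad \int\Big(\int_Ef\Big)dE=\frac{2\pi}\kappa\int_{\R^N}\frac{f(y)}{|y|^{N-2}}\,dy .
\end{equation}
The second identity is a case of the Blaschke--Petkantschin formula, and follows from polar coordinates.

Consider the planes $P=z+E$, $z\in E^\perp$, with the measure $dz\,dE$. For almost every $P$, the restriction of $u$ belongs to $H^1(P)$, its gradient is $\pi_E\nabla u$, and $|\{u>0\}\cap P|\le\int_P\rho$. Applying \eqref{SV} to $v=Nu/2$, we find
\begin{equation}\label{plane}
\int_P\Big(Nu-\frac{N^2}4|\pi_E\nabla u|^2\Big)\le\frac1{8\pi}\Big(\int_P\rho\Big)^2 .
\end{equation}
Now $\int_{E^\perp}(\int_{z+E}\rho)^2dz=\int_{\R^N}\rho(x)\int_E\rho(x+y)\,dy\,dx$. Integrating \eqref{plane} and using \eqref{BP}, we obtain $\frac N2\int(2u-|\nabla u|^2)\le\frac14I(\rho)$, which is \eqref{ineq}.

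For a ball and its torsion function, \eqref{plane} is an equality on every plane. Conversely, suppose that equality holds in \eqref{ineq}, and hence in \eqref{plane} for almost every $P$. Set $D=\{u>0\}$ and $H=u+|x|^2/(2N)$. On almost every $P$ we then have $\rho=\chi_D$, and $H$ is affine on $D\cap P$. By \eqref{BP} it follows that
\[
H(y)=H(x)+\nabla H(x)\cdot(y-x)\quad\text{for almost every }(x,y)\in D\times D .
\]
Fixing a suitable $x$, we see that $u=u_0:=(R^2-|y-y_0|^2)/(2N)$ almost everywhere in $D$, for some $R$ and $y_0$. Thus $D\subset B_R(y_0)$ up to a null set, and $\chi_D=u/u_0$ belongs to $H^1_{\rm loc}(B_R(y_0))$. So $\chi_D$ is constant in this ball, and $D=B_R(y_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We test the equation with $|x|^2\chi(x/R)$, where $\chi$ is a cutoff function, and let $R\to\infty$. This is allowed because $p\le C\rho$ and $b$ is bounded. By symmetrization in $(x,y)$ we have $2\int\rho\,x\cdot b=-I(\rho)$. Hence
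\[
\frac d{dt}\int|x|^2\rho(t)=-\mathcal J(t),\qquad \mathcal J(t)=I(\rho(t))-2N\int p(t).
\]
Since $\int p=\int(2p-|\nabla p|^2)$, Proposition~\ref{P:ineq} gives $\mathcal J\ge0$. So the second moment is nonincreasing and $\int_0^\infty\mathcal J<\infty$.

Let $t_n\to\infty$. Since $\int_{t_n}^\infty\mathcal J\to0$, there are times $t_n'$ at which Lemma~\ref{L:p} holds, such that $t_n'-t_n\to0$ and $\mathcal J(t_n')\to0$. Along a subsequence, $\rho(t_n')\rightharpoonup\bar\rho$ in $L^2$ and $p(t_n')\rightharpoonup u$ in $H^1$. Because the second moments are bounded, $\bar\rho$ satisfies \eqref{norm} and $I(\rho(t_n'))\to I(\bar\rho)$. For the same reason, and because $p\le C\rho$, we have $p(t_n')\to u$ in $L^1$. Therefore $u(1-\bar\rho)=0$ and
\[
2N\int(2u-|\nabla u|^2)\ge\lim 2N\int p(t_n')=I(\bar\rho).
\]
By Proposition~\ref{P:ineq} and \eqref{norm}, $\bar\rho=\chi_B$. The equation shows that $\rho$ is Lipschitz in time with values in $H^{-1}$, so that $\rho(t_n)\rightharpoonup\chi_B$ as well. We conclude by noting that $\|\rho-\chi_B\|_{L^q}^q\le\|\rho-\chi_B\|_{L^1}=2\int_B(1-\rho)$. \qed

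\begin{corollary}\label{C:p}
For every $\theta>0$, the averages $\fint_t^{t+\theta}p(s)\,ds$ converge in $L^2_{\rm loc}$, as $t\to\infty$, to $p_\infty=(1-|x|^2)_+/(2N)$.
\end{corollary}

\begin{proof}
These averages are bounded in $H^1(\R^N)$. By the equation and Theorem~\ref{T1}, their Laplacians tend to $\dv(\chi_Bb[\chi_B])=\Delta p_\infty$. This identifies every weak limit.
\end{proof}

\section{Convergence of the support}\label{S:supp}

\subsection{Confinement}
We prove part (1) of Theorem~\ref{T2}. For $N\le3$ the exponent of $R$ in \eqref{small} is positive, so any compactly supported datum satisfies \eqref{small} with $R$ large. We may thus assume \eqref{small}.

The function $(|x|^2-1)(\rho-\chi_B)$ is nonnegative, and its integral is nonincreasing by Theorem~\ref{T1}. Hence
\begin{equation}\label{tail}
\sup_{t\ge0}\int_{|x|>R}\rho(t)\le2c_*R^{-N(N-2)/2}.
\end{equation}
For small $c_*$, at least half of the mass therefore stays in $B_R$. We claim that, if $\supp\rho(t)\subset\overline{B_{5R}}$ for $t\in[0,T]$, then $\supp\rho(t)\subset\overline{B_{4R}}$ for $t\in[0,T]$.

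Set $R_k=(4-2^{-k})R$ and $d_k=R_{k+1}-R_k$. Let $m_k$ and $Q_k$ be the suprema over $[0,T]$ of $\int_{|x|>R_k}\rho$ and of $\sup_{|x|>R_k}p$. By Lemma~\ref{L:p},
\[
Q_{k+1}\le C2^{Nk}m_k^{2/N}.
\]
Let $\psi$ be a smooth convex radial function which vanishes on $B_{R_k}$, such that $\psi'=1$ for $|x|\ge R_k+d_k/2$ and $\Delta\psi\le C/d_k$. We have
\[
-\int\rho b\cdot\nabla\psi=\frac1{2\kappa}\iint\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^N}\rho(x)\rho(y)\,dx\,dy ,
\]
and the integrand is nonnegative by convexity. Keeping only the pairs with $|y|<R$ and $3R\le|x|\le5R$, we bound this quantity from below by $cR^{1-N}\int\rho\psi'\ge cR^{-N}\int\rho\psi$. Thus $Y(t)=\int\rho(t)\psi$ satisfies
\[
Y(0)=0,\qquad Y'\le Cd_k^{-1}Q_km_k-cR^{-N}Y .
\]
It follows that $Y\le CR^Nd_k^{-1}Q_km_k$, whatever the value of $T$. As $\psi\ge d_k/2$ outside $B_{R_{k+1}}$, we get $m_{k+1}\le C4^kR^{N-2}Q_km_k$, and so
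\[
m_{k+2}\le CR^{N-2}\,2^{(N+2)k}\,m_k^{1+2/N}.
\]
By \eqref{DG} and \eqref{tail}, $m_k\to0$ if $c_*$ is small. This proves the claim.

Now suppose that $\supp\rho(T)\subset\overline{B_{4R}}$ and let $|x_0|\ge4R+1$. We apply Lemma~\ref{L:drop} in the unit ball, with $t_0=T$, $r=1$, $\xi\equiv x_0$, $\delta=1/4$, and $\theta=\theta(N)$ so small that \eqref{drift} holds. Its smallness assumption follows from \eqref{tail}. We find that $\supp\rho(t)\subset\overline{B_{5R}}$ for $T\le t\le T+\theta$. By the claim and induction, $\supp\rho(t)\subset\overline{B_{4R}}$ for all $t$. \qed

\subsection{Convergence in Hausdorff distance}
Let $O_t$ and $Z_t$ be the largest open sets in which, respectively, $\rho(t)=1$ and $\rho(t)=0$ almost everywhere. The free boundary is the closed set
\[
\Gamma_t=\R^N\setminus(O_t\cup Z_t).
\]
At this stage it may have interior points. A connected set which does not meet $\Gamma_t$ lies in $O_t$ or in $Z_t$.

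\begin{proposition}\label{P:H}
For a confined solution and any $\eta>0$, we have $B_{1-\eta}\subset O_t$ and $\supp\rho(t)\subset B_{1+\eta}$ for all large $t$.
\end{proposition}

\begin{proof}
Let $x_0\in B$. Choose $r$ so small that $B_r(x_0)\subset B$ and $p_\infty\ge2r^2$ in $B_r(x_0)$. We apply Lemma~\ref{L:hole} with $\xi\equiv x_0$, $R=1$, $\delta=1/4$ and $\theta=\theta(N)$ as above. As $t_0\to\infty$, we have $\liminf A\ge\theta r$ by Corollary~\ref{C:p}, and $\int_{B_1}\sigma(0)\to0$ by Theorem~\ref{T1}. So $B_{r/2}(x_0)\subset O_t$ for all large $t$. The first inclusion follows by covering $\overline{B_{1-\eta}}$ with finitely many such balls.

Let $R_*=\limsup_{t\to\infty}\max\{|x|:x\in\supp\rho(t)\}$, which is finite, and suppose that $R_*>1$. Outside $B$, the field $b(t)$ converges locally uniformly to $-x/(N|x|^N)$. Put $g=R_*^{1-N}/N$ and $\theta=2/g$. For $\omega\in S$ and $r<R_*-1$, consider the curve
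\[
\xi(t)=\big(R_*+2r-g(t-t_0)\big)\omega,\qquad t_0\le t\le t_0+r\theta,
\]
which ends at $R_*\omega$. In $B_r(\xi(t))$ we have $|b-\xi'|\le Cr+o(1)$ as $t_0\to\infty$, uniformly in $\omega$. We fix $r$ so small that \eqref{drift} holds with $R=1$ and $\delta=1/4$ for large $t_0$. For large $t_0$ the moving ball is initially empty. It stays outside $B$, so the mass which it contains tends to zero uniformly. By Lemma~\ref{L:drop}, $B_{r/2}(R_*\omega)\subset Z_t$ for all $\omega$ and all large $t$. This contradicts the definition of $R_*$.
\end{proof}

\section{Eventual regularity}\label{S:reg}

We use the following result of Caffarelli \cite{Ca77,Ca98}, combined with the higher regularity theorem of Kinderlehrer and Nirenberg \cite{KN}; see also \cite{PSU}.

\begin{proposition}\label{P:Caf}
There exist $\varepsilon_0,\varrho_0\in(0,1/2)$ and $C_0$, depending only on $N$, with the following property. If $u\ge0$ satisfies $\Delta u=\chi_{\{u>0\}}$ and $|u-\frac12(y_N)_-^2|\le\varepsilon_0$ in $B_{1/2}$, then
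\[
\{u>0\}\cap B_{\varrho_0}=\{y_N<g(y')\}\cap B_{\varrho_0}
\]
for some function $g$ with $\|g\|_{C^2(\R^{N-1})}\le C_0$.
\end{proposition}

\subsection{Flat densities}
Recall that $K=N(N+2)/2$, and fix
\[
\alpha=\frac1{64\,(N(K+3)+2)} .
\]

\begin{definition}
We say that $\rho(t)$ is $(\eta,M)$-flat if $\supp\rho(t)\subset B_2$ and if, for every $z\in\Gamma_t$, there is a unit vector $\nu$ such that
\[
z+y\in O_t\ \text{ if }\ y\cdot\nu<-\eta-M|y|^{1+\alpha},\qquad z+y\in Z_t\ \text{ if }\ y\cdot\nu>\eta+M|y|^{1+\alpha}.
\]
\end{definition}

We shall compare normals as follows. Suppose that, for $|y|<d$, we have $z+y\in Z_t$ when $y\cdot\nu>e$ and $z+y\in O_t$ when $y\cdot\nu'<-e$. Taking $y$ parallel to $\nu-\nu'$, we see that
\begin{equation}\label{normals}
|\nu-\nu'|\le2e/d .
\end{equation}

\begin{lemma}\label{L:lin}
Suppose that $\rho(t)$ is $(\eta,2)$-flat with $\eta\le c$, and that Lemma~\ref{L:p} holds at time $t$. Let $d=\dist(x,\Gamma_t)$. Then $p(t,x)\le C(d+\eta)$ almost everywhere. If $x\in O_t$ and $d\ge16\eta$, then $p(t,x)\ge cd$.
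\end{lemma}

\begin{proof}
The set $W=\{y:y\cdot\nu<-4|y|^{1+\alpha}\}$ is a bounded convex $C^{1,\alpha}$ domain, which is fixed up to a rotation. In a bounded $C^{1,\alpha}$ domain the torsion function is comparable to the distance to the boundary, by the boundary gradient estimate and Hopf's lemma \cite{GT,Wi}.

Let $z\in\Gamma_t$ be nearest to $x$, and let $\nu$ be the associated vector. For small $\eta$, flatness gives
\[
z-2\eta\nu+W\subset O_t,\qquad z+2\eta\nu-W\subset Z_t .
\]
Since $\Delta p\ge-1$, the pressure is at most the torsion function of $z+2\eta\nu+(B_5\setminus(-\overline W))$. This gives the upper bound.

Let $x\in O_t$. Then $p(x)\ge d^2/(2N)$, so we may assume that $d$ is small. The point $x+d\nu$ is not in $Z_t$. Hence $(x-z)\cdot\nu+d\le\eta+2(2d)^{1+\alpha}\le d/2$. It follows that $B_{d/8}(x)\subset z-2\eta\nu+W$. The pressure is at least the torsion function of this last set, which gives the lower bound.
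\end{proof}

\subsection{Improvement of flatness}

\begin{proposition}\label{P:imp}
There exist $L\ge1$ and $r_0>0$, depending only on $N$, such that the following holds for $0<r\le r_0$, $1\le M\le2$ and $t_0\ge Lr$. If $\rho(t)$ is $(r^{1+8\alpha},M)$-flat for all $t\in[t_0-Lr,t_0]$, then $\rho(t_0)$ is $\big((r/2)^{1+8\alpha},M+r^{\alpha^2}\big)$-flat.
\end{proposition}

\begin{proof}
The constant $L$ is fixed in the second step, and $r_0$ is chosen last. Put
\[
\delta=r^{16\alpha},\qquad\tau=\delta^{K+2},\qquad\text{so that}\qquad r^{1/4}=\delta^2(\delta\tau)^N\le\tau .
\]

\step{First step: the free falling frame.}
Let $z\in\Gamma_{t_0}$. We may assume that the associated vector is $\nu=e_N$. By Peano's theorem there is a curve with $\xi'=b(t,\xi)$ and $\xi(t_0)=z$. Until the last step we work with the rescaled solution for $s\in[-L,0]$, and we denote the rescaled sets by $O_s,Z_s,\Gamma_s$. Thus $0\in\Gamma_0$, and $|b|\le Cr^{1/2}$ in $B_8$. Flatness and Lemma~\ref{L:lin} give the following two facts.
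\begin{itemize}
\item[(F)] If $y_*\in\Gamma_s$, there is a unit vector $\nu_*$ such that a point $y\in B_1(y_*)$ lies in $O_s$ if $(y-y_*)\cdot\nu_*<-3r^\alpha$, and in $Z_s$ if $(y-y_*)\cdot\nu_*>3r^\alpha$.
\item[(P)] For almost every $s$, with $d=\dist(y,\Gamma_s)$, we have $p\le C(d+1)$. Moreover $p\ge cd$ if $y\in O_s$ and $d\ge r^\alpha$.
\end{itemize}
By \eqref{resc}, for $s\le s'$ and $0\le\varphi\in H^1_0(B_8)$,
\begin{equation}\label{mono}
\int\sigma(s')\varphi\le\int\sigma(s)\varphi+CLr^{1/2}\|\nabla\varphi\|_{L^1}.
\end{equation}
By \eqref{shrink}, a ball contained in $O_s\cap B_8$ is contained in $O_{s'}$ once its radius is reduced by $CLr^{1/2}$. Since $0\in\Gamma_0$, the ball $B_4$ is never contained in $O_s$. So it either meets $\Gamma_s$ or lies in $Z_s$, and in both cases $p(s)\le C$ in $B_4$. As $\Delta p\ge-1$, Caccioppoli's inequality gives $\|\nabla p(s)\|_{L^2(B_2)}\le C$. The equation then yields
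\begin{equation}\label{time}
\|\rho(s')-\rho(s)\|_{H^{-1}(B_1)}\le C|s'-s| .
\end{equation}

\step{Second step: the ball is initially empty.}
We claim that $\rho(-L)=0$ in $B_1$ if $L$ is large. Otherwise $B_1$ meets $\Gamma_{-L}$ or lies in $O_{-L}$. By (F), the set $O_{-L}\cap B_2$ then contains a ball of radius $1/4$. The concentric ball of radius $1/8$ lies in $O_s$ for all $s\in[-L,0]$. By (P), $\fint_{B_2}p(s)\ge c$, with $c$ independent of $L$. We apply Lemma~\ref{L:hole} on $[-L,0]\times B_4$, with $1/4$ in the role of $\delta$. Here $A\ge cL$, while $\int_{B_4}\sigma\le|B_4|$. For $L=L(N)$ large and $r$ small, the lemma gives $B_2\subset O_0$, which is a contradiction. We fix such an $L$.

\step{Third step: the Baiocchi--Duvaut transform.}
Set
\[
w=\int_{-L}^{-\tau}p(s)\,ds,\qquad F=\int_{-L}^{-\tau}\rho(s)b(s)\,ds .
\]
By the first two steps,
\[
\Delta w=\rho(-\tau)+\dv F,\qquad 0\le w\le C,\qquad|F|\le Cr^{1/2}\qquad\text{in }B_1 .
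\]
We use \eqref{mono} with $s'=-\tau$ and $\varphi=\chi p(s)$, where $\chi\in C_c^\infty(B_2)$ is nonnegative and equals $1$ on $B_1$. Since $\sigma(s)p(s)=0$, an integration in $s$ gives
\[
\int_{B_1}\sigma(-\tau)\,w\le Cr^{1/2}.
\]
Let $u$ minimize $\int_{B_1}(\frac12|\nabla u|^2+u_+)$ in $w+H^1_0(B_1)$. Then $0\le u\le C$ and $\Delta u=\chi_U$, where $U=\{u>0\}$; see for instance \cite[Section~4]{AK}. Observe that
\[
(\rho(-\tau)-\chi_U)(w-u)=(1-\chi_U)w+\sigma(-\tau)u-\sigma(-\tau)w\ge-\sigma(-\tau)w .
\]
Testing the equation for $w-u$ with $w-u$, we obtain
\[
\int_{B_1}|\nabla(w-u)|^2\le\int_{B_1}\sigma(-\tau)w+\int_{B_1}F\cdot\nabla(w-u).
\]
Hence $\|\nabla(w-u)\|_{L^2(B_1)}\le Cr^{1/4}$, and consequently
\begin{equation}\label{close}
\|\rho(-\tau)-\chi_U\|_{H^{-1}(B_1)}\le Cr^{1/4}.
\end{equation}

\step{Fourth step: regularity of $U$.}
By \eqref{close}, \eqref{time} and the flatness at $z$, we have $\|\chi_U-\chi_{\{y_N<0\}}\|_{H^{-1}(B_1)}\le Cr^{\alpha/2}$. This implies that Proposition~\ref{P:Caf} applies to $u$ if $r_0$ is small. Indeed, take any sequence of such functions $u$ with $r\to0$. A subsequence converges locally uniformly to a function $\bar u$ with $\Delta\bar u=\chi_{\{y_N<0\}}$. Passing to the limit in $u(1-\chi_U)=0$, we find that $\bar u=0$ for $y_N>0$. The harmonic function $\bar u-\frac12(y_N)_-^2$ then vanishes on half of $B_1$, and hence on $B_1$.

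Let $\Sigma$ be the graph of the function $g$ given by Proposition~\ref{P:Caf}. Fix $\varrho=\varrho(N)\le\varrho_0/4$ such that both sides of $\Sigma$ satisfy the interior ball condition with radius $2\varrho$.

\step{Fifth step: removing droplets and cavities.}
Let $y\in B_\varrho$ with $\dist(y,\Sigma)\ge3\delta$. We claim that $y\in Z_0$ if $y$ is above $\Sigma$, and that $y\in O_0$ if $y$ is below $\Sigma$.

There is a ball $B_{\varrho+\delta}(y_0)\subset B_{\varrho_0}$, on the same side of $\Sigma$ as $y$, with $|y-y_0|\le\varrho-2\delta<(1-2\delta)\varrho$. Let $0\le\varphi\le1$ equal $1$ on $B_\varrho(y_0)$ and vanish outside $B_{\varrho+\delta}(y_0)$, with $|\nabla\varphi|\le1/\delta$. For small $r$, the condition \eqref{drift} holds in $B_\varrho(y_0)$ on every subinterval of $[-L,0]$.

Suppose that $y$ is above $\Sigma$. By \eqref{close}, $\int\rho(-\tau)\varphi\le Cr^{1/4}/\delta$. Using \eqref{mono} for $s\le-\tau$ and \eqref{time} for $s\ge-\tau$, we get
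\[
\sup_{-L\le s\le0}\int_{B_\varrho(y_0)}\rho(s)\le C\tau/\delta=C\delta^{K+1}.
\]
This ball is empty at time $-L$. Lemma~\ref{L:drop} on $[-L,0]$ gives $y\in Z_0$.

Suppose that $y$ is below $\Sigma$. By \eqref{close} and \eqref{mono},
\[
\sup_{-\tau\le s\le0}\int_{B_\varrho(y_0)}\sigma(s)\le Cr^{1/4}/\delta=C\delta(\delta\tau)^N .
\]
In view of (F), for these $s$ the ball $B_{\varrho/2}(y_0)$ can neither meet $\Gamma_s$ nor lie in $Z_s$. So it lies in $O_s$, and by (P) the average of $p(s)$ over it is at least $c$. Lemma~\ref{L:hole} applies on $[-\tau,0]$ with $A\ge c\tau$, and gives $y\in O_0$.

\step{Sixth step: conclusion.}
Since $0\in\Gamma_0$, the fifth step shows that $\dist(0,\Sigma)<3\delta$. Let $\nu'$ be the upward unit normal to $\Sigma$ at $(0,g(0))$. We return to the original variables. By Taylor's formula, for $|y|<\varrho r$,
\begin{equation}\label{new}
z+y\in O_{t_0}\ \text{ if }\ y\cdot\nu'<-e(y),\qquad z+y\in Z_{t_0}\ \text{ if }\ y\cdot\nu'>e(y),
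\end{equation}
where $e(y)=C(r^{1+16\alpha}+|y|^2/r)$. We compare this with the assumed flatness in the ball of radius $d=r^{1+4\alpha}$. By \eqref{normals},
\[
|\nu-\nu'|\le C(r^{4\alpha}+d^\alpha)\le Cr^{\alpha+4\alpha^2}.
\]
We now check the required flatness at $z$, with the vector $\nu'$. If $|y|\le r^{1+2\alpha}$, it follows from \eqref{new}, because
\[
e(y)\le Cr^{1+16\alpha}+Cr^{\alpha-2\alpha^2}|y|^{1+\alpha}\le(r/2)^{1+8\alpha}+|y|^{1+\alpha}.
\]
If $|y|\ge r^{1+2\alpha}$, it follows from the assumed flatness, because
\[
r^{1+8\alpha}+|\nu-\nu'||y|\le Cr^{\alpha+4\alpha^2}|y|\le Cr^{2\alpha^2}|y|^{1+\alpha}\le r^{\alpha^2}|y|^{1+\alpha}.\qedhere
\]
\end{proof}

\subsection{The free boundary is a $C^{1,\alpha}$ graph}

\begin{corollary}\label{C:graph}
For a confined solution and all large $t$, we have $\rho(t)=\chi_{\Omega_{h(t)}}$ with $\|h(t)\|_{C^{1,\alpha}(S)}\le C$. Moreover $h(t)\to0$ in $C^{1,\alpha/2}(S)$.
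\end{corollary}

\begin{proof}
Choose $r\le r_0$ so small that the numbers $r_k=2^{-k}r$ satisfy $\sum r_k^{\alpha^2}\le1$ and $L\sum r_k\le1$. Put $\eta=r^{1+8\alpha}$. By Proposition~\ref{P:H} there is $T_0$ such that $B_{1-\eta/2}\subset O_t$ and $\supp\rho(t)\subset B_{1+\eta/2}$ for $t\ge T_0$. Then $\rho(t)$ is $(\eta,1)$-flat, with $\nu=z/|z|$. Indeed, $y\cdot\nu>\eta$ implies $|z+y|>|z|+\eta$, while $y\cdot\nu<-\eta-|y|^{1+\alpha}$ implies $|y|<1$ and $|z+y|<|z|-\eta$.

We apply Proposition~\ref{P:imp} at the scales $r_k$ in turn. For $t\ge T_0+1$, the density $\rho(t)$ is $(r_k^{1+8\alpha},2)$-flat for every $k$. By compactness of $S$, it is $(0,2)$-flat. Let $\nu(z)$ be the corresponding vector at $z\in\Gamma_t$. We have $|(z'-z)\cdot\nu(z')|\le2|z-z'|^{1+\alpha}$ for $z,z'\in\Gamma_t$, so \eqref{normals} with $d=|z-z'|$ gives
\[
|\nu(z)-\nu(z')|\le C|z-z'|^\alpha .
\]
If the inclusions of Proposition~\ref{P:H} hold with some $\eta'$, then \eqref{normals} with $d=\sqrt{\eta'}$ gives $|\nu(z)-z/|z||\le C\eta'^{\alpha/2}$. Hence, for large $t$, a ray from the origin passes from $O_t$ to $Z_t$ whenever it meets $\Gamma_t$. It therefore meets $\Gamma_t$ exactly once, and $O_t=\Omega_{h(t)}$.

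The function $h(t)$ is continuous because $\Gamma_t$ is compact. By flatness it is differentiable, with $\nabla h=(1+h)(\omega-\nu/(\nu\cdot\omega))$ at $\omega\in S$. This gives the $C^{1,\alpha}$ bound. The convergence follows from Proposition~\ref{P:H} by interpolation.
\end{proof}

\section{Analyticity and the rate of convergence}\label{S:an}

We now complete the proof of Theorem~\ref{T2}. The methods of this section are classical: maximal regularity in the spirit of Da Prato and Grisvard \cite{DPG}, and Angenent's parameter trick \cite{An}. Set $\beta=\alpha/2$. We denote by $\|\cdot\|_0$ and $\|\cdot\|_1$ rotation invariant norms on $C^\beta(S)$ and $C^{1,\beta}(S)$.

\subsection{The equation for the graph}
Let $p_h$ be the torsion function of $\Omega_h$, let $\Phi_h=\cN*\chi_{\Omega_h}$, and put $q_h=p_h+\Phi_h$. The function $q_h$ is harmonic in $\Omega_h$ and $C^1$ up to the boundary.

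By Corollary~\ref{C:graph} and the weak continuity of $\rho$, the map $t\mapsto h(t)\in C^{1,\beta}(S)$ is continuous for large $t$. By Lemma~\ref{L:p}, $p(t)=p_{h(t)}$ for almost every such $t$. We test the equation with functions which depend only on $x/|x|$ near $S$, and use the divergence theorem. This gives
\begin{equation}\label{h}
\partial_th=\mathcal F(h),\qquad \mathcal F(h)(\omega)=-\nabla q_h\big((1+h)\omega\big)\cdot\Big(\omega-\frac{\nabla h}{1+h}\Big).
\end{equation}
The map $\mathcal F$ commutes with rotations and vanishes on constants. Let $\cL$ be the operator which multiplies spherical harmonics of degree $\ell$ by
\[
\lambda_0=0,\qquad\lambda_\ell=\ell\Big(\frac1N-\frac1{2\ell+N-2}\Big)\quad(\ell\ge1).
\]
Note that $0=\lambda_1<\lambda_2<\lambda_3<\cdots$ and that $\lambda_2=\lambda$.

\begin{lemma}\label{L:F}
For every $\beta'\in(0,1)$, the map $\mathcal F\colon C^{1,\beta'}(S)\to C^{\beta'}(S)$ is the sum of a convergent power series near $0$, and $\mathcal F'(0)=-\cL$.
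\end{lemma}

\begin{proof}
Let $\Theta(x)=x+\chi(|x|)h(x)x$, where $\chi\in C^\infty_c((1/2,3/2))$ and $\chi(1)=1$. Set $J=\det D\Theta$ and $\mathsf A=J(D\Theta)^{-1}(D\Theta)^{-T}$. Both are analytic functions of $h$ with values in $C^{\beta'}$. The function $\tilde p=p_h\circ\Theta$ vanishes on $S$ and solves
\[
-\Delta\tilde p=J+\dv((\mathsf A-I)\nabla\tilde p)\quad\text{in }B .
\]
The function $\tilde\Phi=\Phi_h\circ\Theta$ solves $\dv(\mathsf A\nabla\tilde\Phi)=J\chi_B$ in $\R^N$, and its gradient tends to zero at infinity. Hence
\[
\nabla\tilde\Phi=\nabla\cN*(J\chi_B)-\nabla\dv\cN*((\mathsf A-I)\nabla\tilde\Phi).
\]
By the Schauder estimates in divergence form \cite[Section~8.11]{GT}, both equations are solved by Neumann series when $h$ is small. Thus $\nabla\tilde p\in C^{\beta'}(\overline B)$ and $\nabla\tilde\Phi\in C^{\beta'}(\overline{B_2})$ are analytic in $h$, and so is $\mathcal F(h)$.

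Let $Y$ be a spherical harmonic of degree $\ell\ge1$ and take $h=\varepsilon Y$. The single layer potential $\cN*(Y\,dS)$ equals $-Y/(2\ell+N-2)$ on $S$, and $\partial_r\Phi_0=1/N$ there. Since $p_h=0$ on $\partial\Omega_h$, we have, uniformly on $S$,
\[
q_h\circ\Theta=\text{const}+\varepsilon\Big(\frac1N-\frac1{2\ell+N-2}\Big)Y+o(\varepsilon).
\]
As $q_0$ is constant in $B$, the derivative of $q_h\circ\Theta$ at $\varepsilon=0$ is harmonic in $B$. Its radial derivative on $S$ is therefore $\lambda_\ell Y$, which gives $\mathcal F'(0)Y=-\lambda_\ell Y$. This determines $\mathcal F'(0)$, since every element of $C^{1,\beta'}$ is a limit in $C^{1,\beta'/2}$ of finite sums of spherical harmonics.
\end{proof}

\begin{lemma}\label{L:max}
Let $f\in C([0,1]\times S)$. For $0\le t\le1$,
\[
\Big\|e^{-t\cL}v+\int_0^te^{-(t-s)\cL}f(s)\,ds\Big\|_1\le C\|v\|_1+C\sup_s\|f(s)\|_0 .
\]
If $\Pi$ is the projection onto the degrees $\ell\le1$, then $\|e^{-t\cL}(I-\Pi)v\|_1\le Ce^{-\lambda t}\|v\|_1$ for all $t\ge0$.
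\end{lemma}

\begin{proof}
Let $Hv$ be the harmonic extension of $v$ to $B$, and let $G$ be the Dirichlet-to-Neumann operator of $B$. Then $H(e^{-tG}v)(x)=Hv(e^{-t}x)$. We recall the Hardy--Littlewood estimates
\[
|\nabla^2Hf(x)|\le C(1-|x|)^{\beta-2}\|f\|_0,\qquad \|v\|_1\simeq\sup_S|v|+\sup_{x\in B}(1-|x|)^{1-\beta}|\nabla^2Hv(x)| .
\]
Since $\int_0^1(1-e^{-s/N}|x|)^{\beta-2}ds\le C(1-|x|)^{\beta-1}$, the first inequality holds with $G/N$ in place of $\cL$.

Write $\cL=G/N-\mathcal K$. For $N=2$ we have $\mathcal Kv=\frac12(v-\fint_Sv)$. For $N\ge3$,
\[
\mathcal K=\frac12-\frac{N-2}2\int_0^\infty e^{-s(2G+N-2)}\,ds .
\]
In both cases $\mathcal K$ is bounded on $C^\beta$ and on $C^{1,\beta}$, and it commutes with $G$. So $e^{-t\cL}=e^{-tG/N}e^{t\mathcal K}$, and the first inequality follows. It implies the second one for $t\le1$. For $t\ge1$ we expand in spherical harmonics and use the linear growth of $\lambda_\ell$.
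\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}
Put $\mathcal Q(h)=\mathcal F(h)+\cL h$, so that $\|\mathcal Q(h)\|_0\le C\|h\|_1^2$ near $0$.

\step{First step: decay.}
Recall that $\|h(t)\|_1\to0$. By \eqref{h}, Duhamel's formula and Lemma~\ref{L:max}, there is $T_1$ such that, for $t\ge T_1$,
\begin{equation}\label{unit}
\sup_{0\le s\le1}\|h(t+s)\|_1\le C\|h(t)\|_1,\qquad\|h(t+1)-e^{-\cL}h(t)\|_1\le C\|h(t)\|_1^2 .
\end{equation}
The conservation of \eqref{norm} reads $\int_S(1+h)^N=\kappa$ and $\int_S(1+h)^{N+1}\omega=0$. It implies that $\|\Pi h\|_1\le C\|h\|_1^2$. If $T_1$ is large, the numbers $a_n=\|h(T_1+n)\|_1$ therefore satisfy
\[
e^{\lambda n}a_n\le Ca_0+C\sum_{j<n}a_j\,e^{\lambda j}a_j .
\]
By Gronwall's lemma, $e^{\lambda n}a_n\le Ca_0\exp(C\sum_{j<n}a_j)$. Since $a_j\to0$, this first gives $a_n=O(e^{-\lambda n/2})$. Then $\sum a_j<\infty$, and the same bound gives $\|h(t)\|_1=O(e^{-\lambda t})$.

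\step{Second step: analyticity.}
Fix a large $t$. For an antisymmetric matrix $\mathsf a$, let $h_{\mathsf a}(s,\omega)=h(t+s,e^{s\mathsf a}\omega)$, $0\le s\le1$. By rotation invariance, $h_{\mathsf a}$ is a fixed point of the map
\[
v\longmapsto e^{-s\cL}h(t)+\int_0^se^{-(s-s')\cL}\big(\mathcal Q(v)+\mathsf a\omega\cdot\nabla v\big)(s')\,ds' .
\]
Consider this map on the Banach space of complex valued $v\in C([0,1]\times S)$ with $\sup_s\|v(s)\|_1<\infty$. The integrand is continuous, by Lemma~\ref{L:F} with $\beta'=\beta/2$. By Lemmas~\ref{L:F} and~\ref{L:max}, for complex $\mathsf a$ with $|\mathsf a|\le c$, the map is a contraction of a ball of radius $C\|h(t)\|_1$, and it is holomorphic in $(v,\mathsf a)$. Its fixed point is thus holomorphic in $\mathsf a$. For real $\mathsf a$ it equals $h_{\mathsf a}$, by \eqref{unit}.

Consequently, for every $\omega\in S$, the function $\mathsf a\mapsto h(t+1,e^{\mathsf a}\omega)$ extends holomorphically to $\{|\mathsf a|<c\}$, where it is bounded by $C\|h(t)\|_1$. Restricted to the matrices $\eta\otimes\omega-\omega\otimes\eta$ with $\eta\perp\omega$, the map $\mathsf a\mapsto e^{\mathsf a}\omega$ gives normal coordinates at $\omega$. Cauchy's estimates and the first step now prove part (3). In particular $h(t)$ is analytic and tends to $0$ in $C^2$, which proves part (2).

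\step{Third step: optimality.}
Consider the ellipsoid $\{\sum x_i^2/a_i^2<1\}$ with $\prod a_i=1$. It is classical that its torsion function and its interior Newtonian potential are both of the form $c_0+\sum c_ix_i^2$, with coefficients depending smoothly on $a=(a_i)$. The velocity is thus $(\gamma_i(a)x_i)_i$, with $\sum\gamma_i(a)=0$. Hence every solution of the system $a_i'=\gamma_i(a)a_i$ yields a solution of \eqref{eq}.

Put $e_i=a_i-1$. Then $h=\sum e_i\omega_i^2+O(|e|^2)$ and $\sum e_i=O(|e|^2)$. So, to first order, $h$ is a spherical harmonic of degree two, and Lemma~\ref{L:F} shows that $e'=-\lambda e+O(|e|^2)$. If $e(0)$ is small and nonzero, then $e^{\lambda t}|e(t)|$ stays between two positive constants. Since $\|\rho(t)-\chi_B\|_{L^1}$ is comparable to $|e(t)|$, this proves part (4). \qed

\appendix

\section{Weak solutions and the gradient flow}\label{S:app}

In this appendix we normalize the mass to be $1$. Let $\mathcal E(\rho)=\frac12\int\rho\,\cN*\rho$, and let $W_2$ be the Wasserstein distance. For $\rho,\hat\rho\in\mathcal M$ of mass $1$, let $\mathsf T$ be the optimal map from $\rho$ to $\hat\rho$, and let $\rho^s=((1-s)\,\mathrm{id}+s\mathsf T)_\#\rho$.

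We use the following facts from \cite{Cr} and \cite[Section~2.1]{CKY}. We have $\rho^s\le1$. There is a log-Lipschitz modulus $\varpi$ such that $\mathcal E$ is convex along $\rho^s$ up to $\varpi$, and in particular
\begin{equation}\label{conv}
-\int\rho\,b[\rho]\cdot(\mathsf T-x)=\frac d{ds}\Big|_{s=0}\mathcal E(\rho^s)\le\mathcal E(\hat\rho)-\mathcal E(\rho)+\varpi(W_2^2(\rho,\hat\rho)).
\end{equation}
The gradient flow is the unique locally absolutely continuous curve starting from $\rho_0$ such that, for every $\hat\rho$ and almost every $t$, the derivative $\frac12\frac d{dt}W_2^2(\rho(t),\hat\rho)$ is at most the right-hand side of \eqref{conv}.

\begin{proposition}
For every $\rho_0\in\mathcal M$ there is a unique solution in the sense of Definition~\ref{D:sol} with $\rho(0)=\rho_0$. Its density is the gradient flow.
\end{proposition}

\begin{proof}
\emph{Existence.} We solve, step by step in time, the uniformly parabolic problem
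\[
\partial_t\rho_n=\Delta\Big(p_n+\frac{\rho_n}n\Big)-\dv(\rho_nb_n),\qquad p_n=n(\rho_n-1)_+,\qquad\rho_n(0)=\rho_0,
\]
with the delayed drift $b_n(t)=b[\min(\rho_n((t-1/n)_+),1)]$. The solution is nonnegative and has constant mass, and $|b_n|\le C$. Testing with $p_n$ gives
\[
\frac d{dt}\,n\int(\rho_n-1)_+^2+\int|\nabla p_n|^2\le C\int\rho_n^2\le C+C\int(\rho_n-1)_+^2 .
\]
Also $|\{p_n>0\}|\le1$. So on bounded time intervals $(\rho_n-1)_+\to0$ in $L^\infty_tL^2_x$, $p_n$ is bounded in $L^2_tH^1_x$, and $\partial_t\rho_n$ is bounded in $L^2_tH^{-2}_x$. Testing with $|x|^2$ bounds the second moments. Along a subsequence, $\rho_n\to\rho$ in $C_tH^{-1}_{\rm loc}$, $p_n\rightharpoonup p$ in $L^2_tH^1_x$, and $b_n\to b[\rho]$ locally uniformly. The limit solves the equation, and $0\le\rho\le1$. The inequality $p_n(1-\rho_n)\le0$ passes to the limit and gives $p(1-\rho)=0$.

\emph{Identification and uniqueness.} We argue as in \cite{DM}. Any solution satisfies the continuity equation with velocity $b-\nabla p$, which is bounded in $L^2(\rho)$. By \cite[Theorems~8.3.1 and~8.4.7]{AGS}, it is Lipschitz for $W_2$, and
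\[
\frac12\frac d{dt}W_2^2(\rho(t),\hat\rho)=\int\rho\,(\nabla p-b)\cdot(\mathsf T-x)\quad\text{for almost every }t .
\]
Since $\rho^s\le1$, we have $|\int\varphi(\rho^s-\rho)|\le s\|\nabla\varphi\|_{L^2}W_2(\rho,\hat\rho)$ for smooth $\varphi$. By density, the derivative of $\int p\rho^s$ at $s=0$ is $\int\rho\nabla p\cdot(\mathsf T-x)$. This derivative is nonpositive, because $\int p\rho^s\le\int p=\int p\rho$. Together with \eqref{conv}, this shows that $\rho$ is the gradient flow. The pressure is then determined by Lemma~\ref{L:p}.
\end{proof}

\end{document}
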